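\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\cv}[1]{\left\Vert#1\right\Vert_{\mathrm{cv}}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Iw}{\mathbf{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fB}{\mathcal{B}}
\newcommand{\fC}{\mathcal{C}}
\newcommand{\fD}{\mathcal{D}}
\newcommand{\fE}{\mathcal{E}}
\newcommand{\fH}{\mathcal{H}}
\newcommand{\fJ}{\mathcal{J}}
\newcommand{\fO}{\mathcal{O}}
\newcommand{\fQ}{\mathcal{Q}}
\newcommand{\fR}{\mathcal{R}}
\newcommand{\fW}{\mathcal{W}}
\newcommand{\Ree}{\mathbb{R}}
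\newcommand{\Zee}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bl}{\mathrm{L}}
\newcommand{\ap}{\mathrm{A}_p}
\newcommand{\cvp}{\mathrm{CV}_p}
\newcommand{\pmp}{\mathrm{PM}_p}
\newcommand{\sop}{\mathrm{S}_0^p}
\newcommand{\pptens}{\hat{\otimes}^p}

\begin{document}

\title[Convolvers on semisimple groups]
{$p$-Convolvers and $p$-pseudo-measures on semisimple Lie groups of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected linear semisimple Lie group, of any real rank.  We prove that
$\cvp(G)=\pmp(G)$ for every $1<p<\infty$ outside a finite set of rational numbers
depending on $G$.  In fact, every convolver of $\bl^p(G)$ is a weak* limit of compactly
supported convolvers of no greater norm, and this remains true with operator coefficients.
We deduce the $p$-operator projective tensor product formulas for the
Fig\`{a}-Talamanca--Herz and $p$-Feichtinger algebras of $G\times H$, where $H$ is an
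arbitrary locally compact group.  In higher rank the approximation property is not available.
We replace it with an inversion theorem for the constant terms of $K$-finite convolvers.
The finitely many excluded exponents are not settled here.
\end{abstract}

\maketitle

\section{Preliminaries}

\subsection{Motivation and Plan}
For a locally compact group $G$ and $1<p<\infty$, two algebras of operators on $\bl^p(G)$
generalise the group von Neumann algebra.  The algebra $\pmp(G)$ of {\em $p$-pseudo-measures}
is the weak*-closed span of the left translations, and is dual to the
Fig\`{a}-Talamanca--Herz algebra $\ap(G)$.  The algebra $\cvp(G)$ of {\em $p$-convolvers}
is the commutant of the right translations.  They coincide for $p=2$, by the commutation theorem.
The question of whether they coincide for other $p$ goes back to Herz, who proved that they do
when $G$ is amenable (\cite{herz2}).  Cowling treated $\mathrm{SL}_2(\Ree)$ in \cite{cowling}.
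The most general published result is that equality holds for groups with the approximation
property (\cite{cowling1,dawss}), or with its $p$-analogue (see \cite{vergara}).

The proof of that result truncates a convolver by means of Herz--Schur multipliers,
and in higher rank this cannot be done.  Simple Lie groups of real rank at least two fail the
approximation property (\cite{lafforgued,haagerupd}), and Vergara showed that they fail the
$p$-approximation property for every $p$ (\cite{vergara}).  We know of no published result
which decides the question for such a group; see the survey \cite[\S 10]{vergara1}.

The same question limits the work of \"{O}ztop and Spronk \cite{oztops}, which is our
starting point.  Their tensor product formula for the $p$-Feichtinger algebras $\sop$, like that
of Daws \cite{daws} for $\ap$, needs a certain map to be injective, and the equality of
convolvers and pseudo-measures is their main means of ensuring this.

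We show that for every connected linear semisimple Lie group $G$
\[
\cvp(G)=\pmp(G)\quad\text{for all but finitely many }p.
\]
The excluded exponents are rational, and we call them {\em resonant}.  For $\mathrm{SL}_n(\Ree)$,
for instance, the equality holds unless $|1-2/p|$ is a non-zero fraction with denominator at most $2n-2$.
What we prove is an analogue of Kaplansky's density theorem, with operator coefficients.
This is Theorem \ref{theo:main}.  It gives the formulas
\[
\ap(G)\pptens\ap(H)\cong\ap(G\times H),\qquad\sop(G)\pptens\sop(H)\cong\sop(G\times H)
\]
with no hypothesis on the locally compact group $H$.

We do truncate, at a radius $R$, but only convolvers which are smooth and $K$-finite.  The
truncation differs from a contractive Schur multiplier, built from a horospherical function,
by an error which carries a factor $1/R$.  Estimating this error by absolute values
loses a power of $R$ which grows with the rank.  To avoid this loss we show that the kernel, restricted
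parallel to any face of the Weyl chamber and suitably weighted, is a Euclidean convolver of norm $R^{o(1)}$.
This property is evident for the constant terms of the kernel, so the problem is to recover
the kernel from them.  We do so in Section \ref{sec:inversion}, by induction on the faces.
Section \ref{sec:truncation} contains the truncation theorem, and Section \ref{sec:density} its consequences.

Several ingredients are classical.  Constant terms and descent to Levi subgroups are due to Harish-Chandra.
The reduction of a convolver to the group $\bar{N}A$ underlies Herz's treatment of the Kunze--Stein
phenomenon (\cite{herz3}), and its use to transfer multiplier estimates from $A$ is found in work of
Ionescu (\cite{ionescu}).  We depend on the Knapp--Stein theory of intertwining operators.

\subsection{Convolvers with operator coefficients}
Let $E$ be an $L^p$-space.  We let $\cvp(G,E)$ denote the space of bounded operators
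on $\bl^p(G,E)$ which commute with right translations.  Our groups $G$ are unimodular, and for
a function $F:G\to\fB(E)$ we write $\lambda_p(F)$ for the operator with kernel $F(xy^{-1})$.
On bounded sets of operators the weak*-topology is the weak operator topology.
A reader who is interested only in $\cvp(G)$ may take $E=\mathbb{C}$.

Let $\fb$ be a Euclidean space, and $\Phi:\fb\to\fB(E)$ be measurable and locally bounded.  For
$\xi$ in $C_c(\fb,E)$ and $\eta$ in $C_c(\fb,E^*)$ we put
\[
[\Phi]_{\xi,\eta}=\iint\langle\Phi(X-X')\xi(X'),\eta(X)\rangle\,dX\,dX'
\]
and let $\cv{\Phi}$ be the supremum of $|[\Phi]_{\xi,\eta}|$ over $\norm{\xi}_p,\norm{\eta}_{p'}\leq1$.
This norm is invariant under translation, and under multiplication by characters.  Hence for a finite
measure $\mu$, and an orthogonal decomposition $\fb=\fb'\oplus\fb''$, we have
\begin{equation}\label{eq:cvrules}
\cv{\hat{\mu}\Phi}\leq\norm{\mu}\cv{\Phi},\qquad
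\cv{\Phi}\leq\int_{\fb'}\cv{\Phi(X'+\cdot)|_{\fb''}}dX'\leq\norm{\Phi}_1.
\end{equation}
A {\em box} is a product of intervals in a fixed system of linear coordinates on $\fb$.

\begin{lemma}\label{lem:box}
If $\dim\fb\leq r$, $R\geq3$ and $\fQ$ is a box with sides at most $R^2$, then
$\cv{1_\fQ\Phi}\leq C(\log R)^r(\cv{\Phi}+\norm{\Phi}_\infty)$.
\end{lemma}

\begin{proof}
Convolve the indicator of each side with the normalised indicator of an interval of length $R^{-2r}$.
This changes $1_\fQ$ by $O(1)$ in $\bl^1(\fb)$.  The Fourier transform of each new factor is
$O(\min\{R^2,|t|^{-1},R^{2r}t^{-2}\})$, so has integral $O(\log R)$.  Now use (\ref{eq:cvrules}).
\end{proof}

\subsection{Semisimple groups}
From now on $G$ is a connected semisimple Lie group with a faithful finite-dimensional
representation.  References for this subsection are \cite{gangolliv,knapp}.
Fix a Cartan decomposition $\mathfrak{g}=\mathfrak{k}\oplus\mathfrak{p}$, with the associated
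inner product on $\mathfrak{g}$, and an Iwasawa decomposition $G=KAN$.  We write
$g\in Ke^{\Iw(g)}N$, so that $\Iw(ge^Xn)=\Iw(g)+X$ for $X$ in $\fa$ and $n$ in $N$.
We identify $\fa$ with its dual, and put $r=\dim\fa$.  Let
$\Sigma\supset\Sigma^+\supset\Delta$ be the restricted, positive and simple roots, $\rho$ the
half sum of positive roots with multiplicities, and $\bar{N}$ the subgroup opposite to $N$.
We write $X\preceq Y$ if $Y-X$ is a non-negative combination of simple roots.

For $I\subset\Delta$ let $\Sigma_I$ be the set of roots in the span $\fa^I$ of $I$.  Let
$\fa_I$ be the orthogonal complement of $\fa^I$, and write $\rho=\rho^I+\rho_I$ accordingly.
The associated standard parabolic subgroup is $L_IU_I$, and its opposite is $L_I\bar{U}_I$.
Here $L_I=M_I\times\exp\fa_I$, and we put $K_I=K\cap L_I$.  Thus $L_\Delta=G$ and $U_\emptyset=N$.
We normalise Haar measures compatibly with the products $\bar{U}_J=\bar{U}_I(\bar{U}_J\cap L_I)$, $J\subset I$.

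The Cartan projection $\kappa_I:L_I\to\fa$ is defined by $l\in K_Ie^{\kappa_I(l)}K_I$ and
$\alpha(\kappa_I(l))\geq0$ for $\alpha$ in $I$.  It satisfies $\kappa_I(le^X)=\kappa_I(l)+X$ for
$X$ in $\fa_I$.  We put
\[
|g|=|\kappa_\Delta(g)|,\qquad\ell(g)=\rho(\kappa_\Delta(g)).
\]
For $x,y,l$ in $L_I$ and $I\subset I'$ we have
\begin{equation}\label{eq:cartan}
|\kappa_I(xly)-\kappa_I(l)|\leq|x|+|y|,\qquad\Iw(l)\preceq\kappa_I(l)\preceq\kappa_{I'}(l).
\end{equation}
Each $g$ in $G$ is uniquely $k_I(g)l_I(g)u_I(g)$, with factors in $K$, $L_I\cap\exp\mathfrak{p}$ and $U_I$.
This decomposition respects conjugation by $K_I$, and $\Iw(l_I(g))=\Iw(g)$.  For $g$ in $G$ and $\bar{n}$ in $\bar{N}$,
\begin{equation}\label{eq:sizes}
\begin{gathered}
|\Iw(g)|\leq|l_I(g)|\leq|g|,\qquad|\log u_I(g)|\leq Ce^{C|g|},\\
\rho(\Iw(\bar{n}))\geq0,\qquad|\bar{n}|\leq C(1+\rho(\Iw(\bar{n}))).
\end{gathered}
\end{equation}
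Finally, by the Gindikin--Karpelevich formula, for $J\subset I$ we have
\begin{equation}\label{eq:gk}
\int_{\bar{U}_J\cap L_I}e^{-(\Lambda+\rho)(\Iw(\bar{u}))}\,d\bar{u}<\infty
\quad\text{if }\langle\Lambda,\beta\rangle>0\text{ for all }\beta\in(\Sigma^+\cap\Sigma_I)\setminus\Sigma_J.
\end{equation}

\subsection{Intertwining operators and resonant exponents}\label{ssec:resonant}
Let $(\tau,V)$ be a finite-dimensional unitary representation of $K$.  For $\beta$ in $\Sigma$ write
$\Lambda_\beta=\langle\Lambda,\beta\rangle/\langle\beta,\beta\rangle$.  An indivisible positive root $\beta$
determines a subgroup of real rank one, with data $\bar{N}_\beta$ and $\varrho_\beta$ in place of $\bar{N}$ and $\rho$.  Put
\[
c_\beta(z)=\int_{\bar{N}_\beta}\tau(k_\emptyset(\bar{n}))\,e^{-(z\beta+\varrho_\beta)(\Iw(\bar{n}))}\,d\bar{n},\qquad\re z>0.
\]
We quote three standard facts.  In them $n_G$ is a positive integer which depends only on $G$.

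{\bf (F1)} {\em The functions $c_\beta(z)$ and $c_\beta(z)^{-1}$ extend holomorphically to
$\mathbb{C}\setminus n_G^{-1}\Zee$.  They grow at most polynomially in each closed vertical strip which
misses $n_G^{-1}\Zee$.}

For $c_\beta$ this follows from the expression of its entries by Gamma functions (\cite{wallach})
and Stirling's formula.  On each $M_\emptyset$-isotypic component the inverse of $c_\beta(z)$ is the opposite
operator at $-z$ times the Plancherel density, and the density is a polynomial times at most one tangent or
cotangent (\cite{knapps,knapps1}).

{\bf (F2)} {\em If $\re\Lambda_\beta>0$ for all $\beta$ in $\Sigma^+\setminus\Sigma_I$, then
\[
\int_{\bar{U}_I}\tau(k_\emptyset(\bar{u}))\,e^{-(\Lambda+\rho)(\Iw(\bar{u}))}\,d\bar{u}
\]
is a positive constant times the product, in a suitable order, of the operators $c_\beta(\Lambda_\beta)$, with $\beta$ indivisible
in $\Sigma^+\setminus\Sigma_I$} (\cite{schiffmann,knapps1}).

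{\bf (F3)} {\em The Harish-Chandra module of an irreducible tempered representation $\pi$ of $M_I$ embeds
in a minimal principal series of $M_I$ with parameters $\omega\in\hat{M}_\emptyset$ and
$\Lambda^0+i\mu$, where $\Lambda^0,\mu\in\fa^I$ and $\Lambda^0_\beta\in n_G^{-1}\Zee$ for all $\beta$ in $\Sigma$.
Finitely many pairs $(\omega,\Lambda^0)$ suffice for all $\pi$ which contain a given $K_I$-type.
For these, $|\mu|^2\leq C+|\pi(\Omega)|$, where $\Omega$ is the Casimir operator of $M_I$.}

Indeed, $\pi$ is a summand of a representation unitarily induced from a discrete series representation
and a character $e^{i\mu}$.  Only finitely many discrete series contain a given $K$-type, and their
infinitesimal characters are integral.  The subrepresentation theorem, induction in stages and comparison of
infinitesimal characters give (F3).  See \cite[Chs.\ VIII, IX, XII]{knapp}.

We call $p\not=2$ {\em resonant} for $G$ if
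\[
\left|1-\tfrac{2}{p}\right|(\rho_I)_\beta\in n_G^{-1}\Zee\quad\text{for some }I\subset\Delta
\text{ and }\beta\in\Sigma^+\setminus\Sigma_I.
\]
The numbers $(\rho_I)_\beta$ are positive and rational, and $0<|1-2/p|<1$.  Hence there are only finitely
many resonant exponents, and all are rational.  Also $p$ is resonant exactly when $p'$ is.

\section{Inversion of the constant term}\label{sec:inversion}

In this section and the next, $p>2$ is not resonant, and
\[
s=2/p',\qquad\text{so that }s-1=1-2/p>0.
\]
We fix $(\tau,V)$.  Constants may depend on $G$, $p$ and $\tau$, but never on the weights
which we now introduce.

\subsection{Weights and constant terms}
An {\em $\eps$-weight} is a function $w:\fa\to\Ree$ for which $w-s\rho$ is Lipschitz with constant at most $\eps$.
By (\ref{eq:sizes}) and (\ref{eq:gk}) we may fix $\eps_0>0$ so that
$\eps_0|X|\leq\frac{s-1}{2}\rho(X)$ whenever $X\succeq0$, and
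\begin{equation}\label{eq:moment}
\int_{\bar{U}_J\cap L_I}e^{2\eps_0|\bar{u}|-s\rho(\Iw(\bar{u}))}\,d\bar{u}<\infty\quad\text{for all }J\subset I.
\end{equation}
All our weights will be $\eps_0$-weights, and so are increasing for $\preceq$.

Let $\fE_I$ be the space of smooth $f:L_I\to V$ with $f(kl)=\tau(k)f(l)$ for $k$ in $K_I$.  Put
\[
\norm{f}_{I,w,j}=\sup_{l\in L_I}\sup_De^{w(\kappa_I(l))}|Df(l)|
\]
where $D$ runs over products of at most $j$ unit vectors of $\mathfrak{l}_I$, acting as
left invariant vector fields.  We only consider functions for which all of these norms are finite.
The norms are invariant under right translation by $K_I$.  By (\ref{eq:cartan}),
$\norm{f|_{L_J}}_{J,w,j}\leq\norm{f}_{I,w,j}$ when $J\subset I$.

We define the {\em constant term} $\fR^I_J:\fE_I\to\fE_J$, and an operator $\fC_I:\fE_I\to\fE_I$, by
\[
\fR^I_Jf(l)=\int_{\bar{U}_J\cap L_I}f(\bar{u}l)\,d\bar{u},\qquad
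\fC_If(l)=\int_{\bar{U}_I}\tau(k_I(\bar{u}))f(l_I(\bar{u})l)\,d\bar{u}.
\]
We write $\fR_J=\fR^\Delta_J$, and note that $\fC_\Delta$ is the identity.  For $J\subsetneq I$ and $l$ in $L_J$, the
{\em depth} of $l$ is
\[
d(l)=\max\Bigl\{0,\min_{\alpha\in I\setminus J}\alpha(\kappa_J(l))\Bigr\}.
\]

\begin{lemma}\label{lem:descent}
{\bf (i)} Both $\norm{\fC_If}_{I,w,j}$ and $\norm{\fR^I_Jf}_{J,w,j}$ are at most $C\norm{f}_{I,w,j}$.

{\bf (ii)} There is $c>0$ such that, for $J\subsetneq I$, $l$ in $L_J$, and $D$ a product of at most $j$ unit vectors of $\mathfrak{l}_J$,
\[
\bigl|D\bigl(\fC_J(f|_{L_J})-\fR^I_J\fC_If\bigr)(l)\bigr|\leq Ce^{-w(\kappa_J(l))-cd(l)}\norm{f}_{I,w,j+1}.
\]
\end{lemma}

\begin{proof}
The operators commute with right translations, so we may suppose that $j=0$.  After translating $f$ on the right
by an element of the relevant group $K_I$ or $K_J$, we may also suppose that we evaluate at $l=e^X$,
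where $X$ is the Cartan projection of $l$.

{\bf (i)} Extend $f$ to $G$ by $\til f(g)=\tau(k_I(g))f(l_I(g))$.  Then $\til f(klu)=\tau(k)f(l)$ for $k\in K$, $l\in L_I$
and $u\in U_I$, and $\fC_If(l)=\int_{\bar{U}_I}\til f(\bar{u}l)\,d\bar{u}$.  By (\ref{eq:cartan}) we have
$|\til f(g)|\leq\norm{f}_{I,w,0}e^{-w(\Iw(g))}$.  Moreover
\begin{equation}\label{eq:weightshift}
w(\Iw(\bar{u}e^X))=w(X+\Iw(\bar{u}))\geq w(X)+s\rho(\Iw(\bar{u}))-\eps_0|\bar{u}|.
\end{equation}
Both estimates now follow from (\ref{eq:moment}).

{\bf (ii)} We have $\fR^I_J\fC_If(e^X)=\int_{\bar{U}_J}\til f(\bar{u}e^X)\,d\bar{u}$.  Write
$\bar{u}=kxu$ with $k=k_J(\bar{u})$ and $x=l_J(\bar{u})$.  Let $u=u'u''$, where $u'\in U_J\cap L_I$ and $u''\in U_I$.  Then
\[
\til f(\bar{u}e^X)=\tau(k)f(xe^X\exp Z),\qquad Z=\operatorname{Ad}(e^{-X})\log u',
\]
whereas the integrand of $\fC_J(f|_{L_J})(e^X)$ is $\tau(k)f(xe^X)$.  If $d=d(l)>0$, then each root of
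$U_J\cap L_I$ is at least $d$ on $X$.  Since $\log u'$ is an orthogonal projection of $\log u$, (\ref{eq:sizes}) gives
$|Z|\leq Ce^{C|\bar{u}|-d}$.  Now $\Iw(xe^X\exp tZ)=X+\Iw(\bar{u})$ for all real $t$.
By the mean value theorem, the two integrands therefore differ by at most
\[
C\min\{1,e^{C|\bar{u}|-d}\}\,e^{-w(X+\Iw(\bar{u}))}\norm{f}_{I,w,1}.
\]
This bound is trivial if $d=0$.  The minimum is at most $e^{\eps_0|\bar{u}|-cd}$ for a suitable $c>0$, and we conclude
by (\ref{eq:weightshift}) and (\ref{eq:moment}).
\end{proof}

\subsection{Inversion in $\bl^2$}
Fix $I$, and write $l_I(\bar{u})=m(\bar{u})e^{Y(\bar{u})}$ with $m(\bar{u})\in M_I$ and $Y(\bar{u})\in\fa_I$.
Let $\fH$ be the space of $F$ in $\bl^2(M_I,V)$ with $F(km)=\tau(k)F(m)$ for $k$ in $K_I$.  The Casimir
operator $\Omega$ is self-adjoint on $\fH$.  For $\zeta$ in the complexification of $\fa_I$ we put
\[
\fJ(\zeta)F(m)=\int_{\bar{U}_I}\tau(k_I(\bar{u}))F(m(\bar{u})m)\,e^{-\zeta(Y(\bar{u}))}\,d\bar{u}.
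\]

\begin{lemma}\label{lem:jinverse}
There are $\eps_1$ in $(0,\eps_0)$ and an integer $\nu$ with the following property.  On the tube
$|\re\zeta-s\rho_I|<3\eps_1$, the function $\fJ(\zeta)$ is bounded and holomorphic with values in $\fB(\fH)$, and
\[
\norm{(1+\Omega^2)^{-\nu}\fJ(\zeta)^{-1}}\leq C(1+|\zeta|)^\nu.
\]
\end{lemma}

\begin{proof}
The function $|F|$ is left $K_I$-invariant, and the image of the measure $e^{-\re\zeta(Y(\bar{u}))}d\bar{u}$ under
$m(\cdot)$ is invariant under conjugation by $K_I$.  Hence Herz's majorisation principle (\cite{herz3})
bounds $\norm{\fJ(\zeta)}$ by the integral, against this measure, of the spherical function
$\Xi(m)=\int_{K_I}e^{-\rho^I(\Iw(mk))}dk$.  That integral equals
\[
\int_{\bar{U}_I}e^{-(\rho^I+\re\zeta)(\Iw(\bar{u}))}\,d\bar{u}.
\]
By (\ref{eq:gk}) it converges whenever $\re\zeta-\rho_I$ is positive on $\Sigma^+\setminus\Sigma_I$, and so for $\re\zeta$ near
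$s\rho_I$.  The same argument shows that the integrals over $|\bar{u}|\leq t$ converge to $\fJ(\zeta)$ in norm,
locally uniformly on this convex domain.

By the Plancherel theorem, $\fJ(\zeta)$ is a direct integral of multiples of the operators
\[
\fJ(\pi,\zeta)=\int_{\bar{U}_I}\tau(k_I(\bar{u}))\otimes\pi(m(\bar{u})^{-1})\,e^{-\zeta(Y(\bar{u}))}\,d\bar{u}
\quad\text{on }(V\otimes H_\pi)^{K_I},
\]
where $\pi$ is irreducible and tempered.  By weak containment these are holomorphic on the same domain,
and obey the same bound.

Embed $\pi$ in a principal series as in (F3).  Evaluation at the identity then places
$(V\otimes H_\pi)^{K_I}$ inside $(V\otimes H_\omega)^{M_\emptyset}$, which has dimension at most $\dim V$.
When $\re\zeta$ is sufficiently positive, $\fJ(\pi,\zeta)$ is the restriction of the integral in (F2), with
\[
\Lambda=\Lambda^0+i\mu+\zeta-\rho_I.
\]
By analytic continuation, $\fJ(\pi,\zeta)$ is a constant times the restriction of $\prod_\beta c_\beta(\Lambda_\beta)$
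wherever the factors are regular.

Since $p$ is not resonant, $\re\Lambda_\beta=\Lambda^0_\beta+(s-1)(\rho_I)_\beta$ lies outside $n_G^{-1}\Zee$ when $\re\zeta=s\rho_I$.
Only finitely many $\Lambda^0$ occur.  So for small $\eps_1$ the numbers $\re\Lambda_\beta$ remain in a compact subset
of $\Ree\setminus n_G^{-1}\Zee$ throughout the tube.  By (F1), every eigenvalue of $\fJ(\pi,\zeta)$ then has modulus
at least a fixed negative power of $2+|\zeta|+|\mu|$.  The norm of $\fJ(\pi,\zeta)$ and the dimension of the space on which it acts
are bounded.  Hence Cramer's rule bounds $\fJ(\pi,\zeta)^{-1}$ by a polynomial in $|\zeta|+|\mu|$.  It remains to use
$|\mu|^2\leq C+|\pi(\Omega)|$.
\end{proof}

\begin{lemma}\label{lem:ltwo}
There is $j_0$ such that for every $\eps_1$-weight $w$ and $f$ in $\fE_I$,
\[
|f(me^X)|\leq Ce^{-w(X)}\norm{\fC_If}_{I,w,j_0}\qquad(m\in M_I,\ X\in\fa_I).
\]
\end{lemma}

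\begin{proof}
For $g$ in $\fE_I$ write $g_X(m)=g(me^X)$.  Since $\kappa_I(m)\succeq0$ for $m$ in $M_I$, we have
$w(\kappa_I(me^X))\geq w(X)+\frac{s+1}{2}\rho^I(\kappa_I(m))$.  As $\frac{s+1}{2}>1$, it follows that
\begin{equation}\label{eq:ltwobound}
\norm{g_X}_\fH\leq Ce^{-w(X)}\norm{g}_{I,w,0}.
\end{equation}
Choose $a>|s\rho_I|+3\eps_1+1$ and an integer $\nu'\geq\nu+r+1$.  The function
\[
\hat{\Gamma}(\zeta)=(a^2-\langle\zeta,\zeta\rangle)^{-\nu'}(1+\Omega^2)^{-\nu'}\fJ(\zeta)^{-1}
\]
is $O((1+|\zeta|)^{-r-1})$ on the tube of Lemma \ref{lem:jinverse}.  It is holomorphic, as one sees on the bounded spectral
subspaces of $\Omega$.  By Fourier inversion and a shift of contour,
$\hat{\Gamma}(\zeta)=\int_{\fa_I}\Gamma(Y)e^{-\zeta(Y)}dY$ for $\re\zeta=s\rho_I$, where
\[
\norm{\Gamma(Y)}_{\fB(\fH)}\leq Ce^{s\rho(Y)-2\eps_1|Y|}.
\]
Let $\fD=(a^2-\nabla^2)^{\nu'}(1+\Omega^2)^{\nu'}$, where $\nabla^2$ is the Laplacian of $\fa_I$.  We claim that
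\[
f_X=\int_{\fa_I}\Gamma(Y)(\fD\fC_If)_{X+Y}\,dY.
\]
If $f$ has compact support in $X$, this is checked by applying the transform $g\mapsto\int g_Xe^{\zeta(X)}dX$,
under which $\fC_I$ becomes $\fJ(\zeta)$.  In general, multiply $f$ by $\chi(X/n)$, where $\chi$ is a bump function
equal to $1$ near $0$.  Then use Lemma \ref{lem:descent} (i) and dominated convergence.

The claim and (\ref{eq:ltwobound}) give $\norm{f_X}_\fH\leq Ce^{-w(X)}\norm{\fC_If}_{I,w,4\nu'+2\nu'}$.  We apply this to the
derivatives of $f$, and finish with the Sobolev inequality on the left translates of a fixed ball in $M_I$.
\end{proof}

\subsection{The inversion theorem}
Lemma \ref{lem:ltwo} loses the whole of the weight on $M_I$, and also some derivatives.  We now recover the weight.
The following notion makes the loss of derivatives harmless.  Let $R$ tend to infinity along a sequence, and let
$f_R$ in $\fE_I$ and weights $w_R$ be given.  We define
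\[
\ord(f)=\sup_{j\geq0}\,\limsup_{R\to\infty}\frac{\log\norm{f_R}_{I,w_R,j}}{\log R}.
\]

\begin{theorem}\label{theo:inversion}
For each $I\subset\Delta$ there is $\eps_I>0$ with the following property.  If the $w_R$ are $\eps_I$-weights
and $\ord(f)<\infty$, then $\ord(f)\leq\ord(\fC_If)$.
\end{theorem}

\begin{proof}
We use induction on $|I|$.  Choose $\eps_I$ at most the number $\eps_1$ of Lemma \ref{lem:jinverse}, and with $2\eps_I\leq\eps_J$ for
all $J\subsetneq I$.  Put $o=\ord(f)$, and suppose that $\ord(\fC_If)\leq b<o$ for some real $b$.  Let $\delta>0$.

Fix $j$.  For each $R$ choose a point and a derivative which attain at least half of $\norm{f_R}_{I,w_R,j}$.
Let $g_R$ be that derivative of $f_R$, translated on the right by a suitable element of $K_I$.  Then
\[
\norm{f_R}_{I,w_R,j}\leq2e^{w_R(X_R)}|g_R(e^{X_R})|
\]
for some $X_R$ with $\alpha(X_R)\geq0$ for $\alpha$ in $I$.  Also $\ord(g)\leq o$ and $\ord(\fC_Ig)\leq b$.  We split the sequence
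into finitely many subsequences, on each of which one of the following cases holds.

{\em Case 1: $\alpha(X_R)\leq\delta\log R$ for all $\alpha$ in $I$.}  This is the only case if $I=\emptyset$.
The component of $X_R$ in $\fa^I$ has length at most $C\delta\log R$.  So Lemma \ref{lem:ltwo} gives
\[
e^{w_R(X_R)}|g_R(e^{X_R})|\leq CR^{C_1\delta}\norm{\fC_Ig_R}_{I,w_R,j_0}\leq R^{b+C_1\delta+o(1)}.
\]

{\em Case 2: $\alpha(X_R)>\delta\log R$ for a fixed $\alpha$ in $I$.}  Put $J=I\setminus\{\alpha\}$ and
\[
w_R'(X)=w_R(X)-\eps_I|X-X_R|.
\]
This is an $\eps_J$-weight, and $w_R'\leq w_R$.  Hence the sequence $g_R|_{L_J}$ has order at most $o$ with respect to $w'_R$.
With $c_1=\min\{c,\eps_I/|\alpha|\}$ we have
\[
c\max\{0,\alpha(X)\}+\eps_I|X-X_R|\geq c_1\alpha(X_R)\quad\text{for all }X.
\]
Thus both parts of Lemma \ref{lem:descent} give, for each $i$,
\[
\norm{\fC_J(g_R|_{L_J})}_{J,w'_R,i}\leq C\norm{\fC_Ig_R}_{I,w_R,i}+CR^{-c_1\delta}\norm{g_R}_{I,w_R,i+1}.
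\]
By the inductive hypothesis, $g_R|_{L_J}$ has order at most $\max\{b,o-c_1\delta\}$ with respect to $w'_R$.
Since $\kappa_J(e^{X_R})=X_R$ and $w'_R(X_R)=w_R(X_R)$, we obtain
\[
e^{w_R(X_R)}|g_R(e^{X_R})|\leq R^{\max\{b,\,o-c_1\delta\}+o(1)}.
\]

The constants $C_1$ and $c_1$ may be chosen independently of $j$, $\alpha$ and $\delta$.  Taking the supremum over $j$, we find that
$o\leq\max\{b+C_1\delta,o-c_1\delta\}$.  For small $\delta$ this is impossible.
\end{proof}

\section{Truncation of convolvers}\label{sec:truncation}

\subsection{Regular kernels}
Let $S\in\cvp(G,E)$ and $h,h'\in C_c^\infty(G)$.  For $x,y$ in $G$ define $\iota_y:E\to\bl^p(G,E)$ and
$\pi_x:\bl^p(G,E)\to E$ by
\[
\iota_yv=h'(\cdot\,y^{-1})v,\qquad\pi_x\xi=\int_Gh(xz^{-1})\xi(z)\,dz.
\]
Since $S$ commutes with right translations, there is a smooth function $T:G\to\fB(E)$ with
\begin{equation}\label{eq:kernel}
\pi_xS\iota_y=T(xy^{-1}),\qquad\lambda_p(h)S\lambda_p(h')=\lambda_p(T).
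\end{equation}
If we take instead a $V$-valued $h$ with $h(kx)=\tau(k)h(x)$, then $T$ has values in $V\otimes\fB(E)$, and
$T(kg)=\tau(k)T(g)$.  We call such a $T$ a {\em regular kernel}.  Its norms are computed coordinatewise, and constants
may now depend on $T$.  Each left invariant derivative $DT$ is again regular, since it arises from $Dh'$.
We apply the results of Section \ref{sec:inversion} to $T$ through the $V$-valued functions
$\langle T(\cdot)v,v'\rangle$, for unit vectors $v$ in $E$ and $v'$ in $E^*$.

\begin{lemma}\label{lem:constantterm}
Let $T$ be a regular kernel.

{\bf (i)} If $P_1$ and $P_2$ are closed subgroups of $G$, with right Haar measures, then the kernel $T(xy^{-1})$ is bounded from
$\bl^p(P_2,E)$ to $\bl^p(P_1,E)$.

{\bf (ii)} $\norm{T(g)}\leq Ce^{-s\ell(g)}$ for $g$ in $G$.

{\bf (iii)} For $I\subset\Delta$ and $l$ in $L_I$, the function $X\mapsto e^{s\rho(X)}\fR_IT(le^X)$ on $\fa_I$ has $\mathrm{cv}$-norm at most
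$Ce^{-s\rho(\kappa_I(l))}$.
\end{lemma}

\begin{proof}
{\bf (i)} For a compact $B\subset G$, the sets $Bz\cap P_i$ have right Haar measure bounded independently of $z$.
So by Schur's test, $\xi\mapsto\int_{P_2}\iota_y\xi(y)\,dy$ is bounded into $\bl^p(G,E)$, and
$\xi\mapsto(\pi_x\xi)_{x\in P_1}$ is bounded on it.  Now use (\ref{eq:kernel}).

{\bf (ii) and (iii)} Part (ii) is the case $I=\Delta$ of (iii).  We run the following argument first for $I=\Delta$,
where no convergence is at issue, and then for all $I$.  In the second run, (ii) and (\ref{eq:moment}) show that
$\int_{\bar{U}_I}\norm{T(\bar{u}l)}d\bar{u}$ is locally bounded in $l$.

By translation invariance we may suppose that $l\in M_I$.  Fix $\xi,\eta$ on $\fa_I$ of norm at most $1$, and put
\[
F(m)=\bigl[X\mapsto e^{s\rho(X)}\fR_IT(me^X)\bigr]_{\xi,\eta},\qquad m\in M_I.
\]
Take $P_1=\exp(\fa_I)\bar{U}_I$ and $P_2=L_I\bar{U}_I$.  In the coordinates $e^X\bar{u}$ and $m^{-1}e^{X'}\bar{u}'$, their right Haar
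measures are $e^{-2\rho(X)}dX\,d\bar{u}$ and $e^{-2\rho(X')}dm\,dX'\,d\bar{u}'$.  For $\chi$ in $C_c(M_I)$ and a F{\o}lner set
$\fO\subset\bar{U}_I$, test the operator of (i) on
\[
\chi(m)e^{2\rho(X')/p}\xi(X')|\fO|^{-1/p}1_\fO(\bar{u}')\quad\text{and}\quad
e^{2\rho(X)/p'}\eta(X)|\fO|^{-1/p'}1_\fO(\bar{u}).
\]
As $\fO$ runs through a F{\o}lner sequence, the integral over $\bar{u}$ and $\bar{u}'$ tends to
\[
\int_{\bar{U}_I}T(e^X\bar{v}e^{-X'}m)\,d\bar{v}=e^{2\rho(X)}\fR_IT(me^{X-X'}).
\]
The exponential factors combine to $e^{s\rho(X-X')}$.  By dominated convergence,
$|\int\chi F\,dm|\leq C\norm{\chi}_p$.  Thus $\norm{F}_{p'}\leq C$, uniformly in $\xi$ and $\eta$.
The same holds for each derivative $DF$, on replacing $T$ by $DT$.

Let $B$ be a ball in $M_I$.  By the Sobolev inequality, $|F(m)|^{p'}\leq C\int_{mB}\Psi$, where $\Psi$ is a finite sum of
functions $|DF|^{p'}$.  Since $\Psi$ is left $K_I$-invariant, we may average over the sets $kmB$, $k\in K_I$.
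With $X=\kappa_I(m)$, this gives
\[
|F(m)|^{p'}\leq C\norm{\Psi}_1\,\bigl|\{k\in K_I:e^{-X}ke^X\in B'\}\bigr|
\]
for a fixed compact set $B'$.  For $k$ in the last set we have $\Iw(e^{-X}k)=-X+O(1)$.
Since $\int_{K_I}e^{-2\rho^I(\Iw(e^{-X}k))}dk=1$, that set has measure at most $Ce^{-2\rho(X)}$.
Hence $|F(m)|\leq Ce^{-s\rho(X)}$.
\end{proof}

\subsection{Restriction to the faces of the chamber}
We now pass from the constant terms of $T$ to $T$ itself.  Boxes in $\fa_I$ refer to the coordinates
$\alpha(X)$, $\alpha\in\Delta\setminus I$.

\begin{proposition}\label{prop:faces}
Let $T$ be a regular kernel.  There is $b_0>0$ such that, for each $\delta>0$, the following holds for all large $R$.
Let $I\subset\Delta$ and $l\in L_I$, and let $\fQ\subset\fa_I$ be a box with sides at most $R^2$.  Suppose that
\[
\alpha(\kappa_I(l)+X)\geq b_0\log R\quad\text{for all }X\in\fQ\text{ and }\alpha\in\Delta\setminus I.
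\]
Then
\[
\cv{X\mapsto1_\fQ(X)e^{s\rho(X)}T(le^X)}\leq R^\delta e^{-s\rho(\kappa_I(l))}.
\]
\end{proposition}

\begin{proof}
For $I=\Delta$ this is Lemma \ref{lem:constantterm} (ii), so fix $I\not=\Delta$.  Let $R\to\infty$ along a sequence.
Take any $l_R$ and $\fQ_R$ as in the statement, and any test functions $\xi_R,\eta_R$ of norm at most $1$.  Define
\begin{gather*}
f_R(l)=\bigl[X\mapsto1_{\fQ_R}(X)e^{s\rho(X)}T(le^X)\bigr]_{\xi_R,\eta_R}\qquad(l\in L_I),\\
w_R(X)=s\rho(X)-\eps_I|X-\kappa_I(l_R)|.
\end{gather*}
Then $f_R\in\fE_I$.  It suffices to prove that $\ord(f)\leq0$, since we may then evaluate at $l_R$.

By (\ref{eq:cartan}) we have $\ell(le^X)\geq\rho(\kappa_I(l))+\rho(X)$.  So Lemma \ref{lem:constantterm} (ii), applied to
the derivatives of $T$, gives $\ord(f)\leq2r$.  By Theorem \ref{theo:inversion} it remains to show that $\ord(\fC_If)\leq0$.

The function $\fC_If_R$ is given by the formula for $f_R$, with $\fC_I(T|_{L_I})$ in place of $T$.  Write
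\[
\fC_I(T|_{L_I})=\fR_IT+\bigl(\fC_I(T|_{L_I})-\fR_IT\bigr).
\]
By Lemmas \ref{lem:constantterm} (iii), \ref{lem:descent} (i) and \ref{lem:box}, the first term contributes at most
$C(\log R)^re^{-s\rho(\kappa_I(l))}$ to $|\fC_If_R(l)|$.  We estimate the second in $\bl^1$, using
Lemma \ref{lem:descent} (ii) for the pair $I\subset\Delta$ and the weight $s\rho$.  It contributes at most
\[
CR^{2r}e^{-s\rho(\kappa_I(l))}\sup_{X\in\fQ_R}e^{-cd(le^X)}.
\]
Here $d(le^X)\geq b_0\log R-C|\kappa_I(l)-\kappa_I(l_R)|$.  After multiplication by $e^{w_R(\kappa_I(l))}$, the second contribution
is therefore at most $CR^{2r-c_2b_0}$, where $c_2>0$ does not depend on $b_0$.  Take $b_0\geq2r/c_2$.
The same estimates hold for the derivatives of $\fC_If_R$, on replacing $T$ by $DT$.
\end{proof}

\subsection{The truncation theorem}
Fix a smooth, positive definite function $\phi$ on $\Ree$, supported in $[-1,1]$, with $\phi(0)=1$.  Thus
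$\phi(x)=\int e^{itx}d\mu(t)$ for a probability measure $\mu$ with finite first moment.

\begin{theorem}\label{theo:truncation}
Let $S\in\cvp(G,E)$.  Let $h,h'\in C_c^\infty(G)$ be left and right $K$-finite, respectively, and let $T$ be given by
(\ref{eq:kernel}).  Put $T_R(g)=\phi(\ell(g)/R)T(g)$.  Then for every $\delta>0$,
\[
\norm{\lambda_p(T_R)}\leq\norm{\lambda_p(T)}+O(R^{-1+\delta})\quad\text{as }R\to\infty.
\]
\end{theorem}

\begin{proof}
{\em Step 1: reduction to $\bar{N}A$.}  For $x=k\bar{n}e^X$ put $\theta(x)=\rho(X)$.  The kernel
\[
\phi\Bigl(\frac{\theta(x)-\theta(y)}{R}\Bigr)T(xy^{-1})=\int e^{it\theta(x)/R}\,T(xy^{-1})\,e^{-it\theta(y)/R}\,d\mu(t)
\]
defines an operator of norm at most $\norm{\lambda_p(T)}$.  We estimate its difference from $\lambda_p(T_R)$.

Write $x=kq$ and $y=k'q'$, with $k,k'\in K$ and $q,q'\in\bar{N}A$.  Haar measure on $G$ is the product of the probability measure on $K$
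and right Haar measure on $\bar{N}A$.  The difference has kernel
$\psi(qq'^{-1})T(kqq'^{-1}k'^{-1})$, where
\[
\psi(\bar{n}e^X)=\phi(\ell(\bar{n}e^X)/R)-\phi(\rho(X)/R).
\]
The two-sided $K$-translates of $T$ span a finite-dimensional space, which is spanned by coordinates of regular kernels.
So it suffices to let $T$ be a regular kernel, and to estimate the operator with kernel $(\psi T)(qq'^{-1})$ on
$\bl^p(\bar{N}A,E)$, for right Haar measure.

Let $\Lambda(q)$ denote left translation on this space.  The operator is
\[
\int_{\bar{N}}\Lambda(\bar{n})\int_\fa(\psi T)(\bar{n}e^X)\,e^{2\rho(X)}\Lambda(e^X)\,dX\,d\bar{n}.
\]
Each $\Lambda(\bar{n})$ is an isometry.  The group $e^{2\rho(X)/p}\Lambda(e^X)$ is isometrically conjugate to the group of
translations on $\bl^p(\fa,\bl^p(\bar{N},E))$.  Hence the norm is at most
\begin{equation}\label{eq:target}
\int_{\bar{N}}\cv{\Psi_{\bar{n}}}d\bar{n},\qquad\Psi_{\bar{n}}(X)=\psi(\bar{n}e^X)e^{s\rho(X)}T(\bar{n}e^X).
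\end{equation}

{\em Step 2: a negligible region.}  Put $\gamma=\ell(\bar{n}e^X)-\rho(X)$ and
$X^-=\max\{0,\max_{\alpha\in\Delta}(-\alpha(X))\}$.  By (\ref{eq:cartan}),
\[
\gamma\geq\rho(\Iw(\bar{n}))\geq0,\qquad\gamma\geq\ell(e^X)-\rho(X)-C|\bar{n}|\geq c_3X^--C|\bar{n}|.
\]
Lemma \ref{lem:constantterm} (ii) gives $\norm{\Psi_{\bar{n}}(X)}\leq Ce^{-s\gamma}$.  We take a convex combination of the two
bounds for $\gamma$, with small weight on the second, and get
\[
\norm{\Psi_{\bar{n}}(X)}\leq Ce^{-s\rho(\Iw(\bar{n}))+\eps_0|\bar{n}|-c_4X^-}.
\]
On the support of $\psi$ we have $\rho(X)\leq R$, and hence $|X|\leq C(R+X^-)$.  Let $b_1$ be a large constant, and put
\[
t_j=b_1^{j+1}\log R,\qquad0\leq j\leq r+1.
\]
By (\ref{eq:moment}), the integral of $\norm{\Psi_{\bar{n}}(X)}$ over the set where $|\bar{n}|>t_0$ or $X^->t_0$
is $O(R^{r-c_5b_1})$.  This is $O(R^{-1})$ if $b_1$ is large.  By (\ref{eq:cvrules}), we may therefore suppose in (\ref{eq:target})
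that $|\bar{n}|\leq t_0$, and restrict $X$ to a box $-t_0\leq\alpha(X)\leq CR$, $\alpha\in\Delta$.

{\em Step 3: decomposition by faces.}  Cut this box along the hyperplanes $\alpha(X)=t_j$.  We obtain a bounded number of cells;
fix one.  There are $r$ simple roots and $r+1$ intervals $(t_j,t_{j+1})$.  So there are $j\leq r$ and $I\subset\Delta$ such that, on the cell,
\[
-t_0\leq\alpha(X)\leq t_j\quad(\alpha\in I),\qquad\alpha(X)\geq t_{j+1}\quad(\alpha\notin I).
\]
Write $X=X'+X''$ with $X'\in\fa^I$ and $X''\in\fa_I$.  Then $|X'|\leq Ct_j$, so $X'$ runs over a set of measure
$O((\log R)^r)$.  For fixed $X'$, the point $X''$ runs over a box $\fQ$ with sides at most $R^2$.

Write $\bar{n}=klu$ with $k=k_I(\bar{n})$, $l=l_I(\bar{n})$ and $u=u_I(\bar{n})$.  Put $l'=le^{X'}$, so that $|l'|\leq Ct_j$.  Then
\[
\bar{n}e^X=kl'e^{X''}\exp Z,\qquad Z=\operatorname{Ad}(e^{-X})\log u.
\]
Every root of $U_I$ is at least $t_{j+1}-Ct_j$ on $X$.  Also $t_{j+1}=b_1t_j$, and $C$ does not depend on $b_1$.
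So if $b_1$ is large, (\ref{eq:sizes}) gives $|Z|\leq R^{-2r-2}$, and moreover
\[
\alpha(\kappa_I(l')+X'')\geq t_{j+1}-Ct_j\geq b_0\log R\qquad(\alpha\notin I).
\]
In particular $\kappa_I(l')+X''$ is dominant, so $\ell(l'e^{X''})=\rho(\kappa_I(l'))+\rho(X'')$.

We now discard the factor $\exp Z$.  This changes $\ell$ by $O(|Z|)$.  As in the proof of Lemma \ref{lem:descent}, it changes
$T$ by $O(|Z|e^{-s\rho(\Iw(\bar{n})+X)})$.  Thus, up to an error whose $\bl^1(\fQ)$-norm is
$O(R^{-2}e^{-s\rho(\Iw(\bar{n}))})$, the function $X''\mapsto1_\fQ(X'')\Psi_{\bar{n}}(X'+X'')$ is the product of
\[
\phi\Bigl(\frac{\rho(X'')+\rho(\kappa_I(l'))}{R}\Bigr)-\phi\Bigl(\frac{\rho(X'')+\rho(X')}{R}\Bigr)
\]
and
\[
e^{s\rho(X')}\tau(k)\,1_\fQ(X'')e^{s\rho(X'')}T(l'e^{X''}).
\]
Both $\rho(\kappa_I(l'))$ and $\rho(X')$ are $O(\log R)$.  Hence the first factor is the Fourier transform of a measure of norm
$O(R^{-1}\log R)$.  By Proposition \ref{prop:faces}, the second has $\mathrm{cv}$-norm at most
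\[
CR^{\delta/2}e^{s\rho(X')-s\rho(\kappa_I(l'))}\leq CR^{\delta/2}e^{-s\rho(\Iw(\bar{n}))},
\]
where we use $\kappa_I(l')\succeq\Iw(l')=\Iw(\bar{n})+X'$.  We integrate over $X'$ by (\ref{eq:cvrules}), sum over the cells,
and integrate over $\bar{n}$ by (\ref{eq:moment}).  This shows that (\ref{eq:target}) is
$O(R^{-1+\delta/2}(\log R)^{r+1})$.
\end{proof}

\section{Density and functorial properties}\label{sec:density}

\subsection{The density theorem}
The {\em slices} of an operator $S$ on $\bl^p(G,E)$ are the operators on $E$ with bilinear forms
$(v,v')\mapsto\langle S(\xi\otimes v),\eta\otimes v'\rangle$, where $\xi\in\bl^p(G)$ and $\eta\in\bl^{p'}(G)$.

\begin{theorem}\label{theo:main}
Let $G$ be a connected linear semisimple Lie group, and let $p\not=2$ be an exponent which is not resonant for $G$.

{\bf (i)} Let $E$ be an $L^p$-space and $\fW\subset\fB(E)$ a weak*-closed subspace.  If $S\in\cvp(G,E)$ has all of its slices in $\fW$,
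then $S$ is the weak* limit of a net $\lambda_p(F_i)$, where $F_i\in C_c(G,\fW)$ and $\norm{\lambda_p(F_i)}\leq\norm{S}$.

{\bf (ii)} $\cvp(G)=\pmp(G)$, and the unit ball of $\lambda_p(C_c(G))$ is weak*-dense in that of $\cvp(G)$.
\end{theorem}

\begin{proof}
{\bf (i)} Taking adjoints exchanges the statements for $p$ and $p'$, so we suppose that $p>2$.
Convolve a smooth approximate identity on $G$ with a non-negative, $K$-finite approximate identity on $K$, on the left and on the right.
We obtain left $K$-finite $h_n$ and right $K$-finite $h_n'$ in $C_c^\infty(G)$, of $\bl^1$-norm $1$, for which
$\lambda_p(h_n)S\lambda_p(h'_n)\to S$ strongly.  It is therefore enough to approximate one of these operators, $\lambda_p(T)$ say.

By (\ref{eq:kernel}) each $T(g)$ is a slice of $S$, so $T_R\in C_c(G,\fW)$.  Theorem \ref{theo:truncation} gives
$\limsup_R\norm{\lambda_p(T_R)}\leq\norm{S}$.  Since $T_R\to T$ uniformly on compact sets, $\lambda_p(T_R)\to\lambda_p(T)$
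weak*.  We finish by multiplying $T_R$ by scalars which tend to $1$.

{\bf (ii)} Take $E=\mathbb{C}$ in (i).
\end{proof}

For $p=2$, part (ii) is the commutation theorem together with Kaplansky's theorem.  So (ii) holds for all but finitely many $p$.

\subsection{Tensor products}
We use the terminology of \cite{daws,oztops}.  Thus $\bar{\otimes}$ is the weak*-closure of the algebraic tensor product, and $\pptens$ is the
$p$-operator projective tensor product.  A linear bijection is a {\em weakly complete} isometry, or isomorphism, if its adjoint is a
complete isometry, or isomorphism.

\begin{corollary}\label{cor:tensor}
Let $G$ and $p$ be as in Theorem \ref{theo:main}, and let $H$ be any locally compact group.

{\bf (i)} $\cvp(G\times H)=\pmp(G)\bar{\otimes}\cvp(H)$.  In particular, $\cvp(G\times H)=\pmp(G\times H)$ whenever $\cvp(H)=\pmp(H)$.

{\bf (ii)} $\ap(G)\pptens\ap(H)\cong\ap(G\times H)$, weakly completely isometrically.

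{\bf (iii)} $\sop(G)\pptens\sop(H)\cong\sop(G\times H)$, weakly completely isomorphically.
\end{corollary}

\begin{proof}
Take $E=\bl^p(H)$.  For $F$ in $C_c(G,\fW)$, the operator $\lambda_p(F)$ is a norm limit of elements of $\lambda_p(C_c(G))\otimes\fW$.
So every $S$ as in Theorem \ref{theo:main} (i) lies in $\pmp(G)\bar{\otimes}\fW$.  We also recall that
$\pmp(G)\bar{\otimes}\pmp(H)=\pmp(G\times H)$; see \cite[Prop.\ 1.9]{oztops}.

{\bf (i)} Take $\fW=\cvp(H)$.

{\bf (ii)} By \cite[Thm.\ 6.3]{daws}, the dual of $\ap(G)\pptens\ap(H)$ is the Fubini product of $\pmp(G)$ and $\pmp(H)$.
An element of the Fubini product belongs to $\cvp(G,E)$ and has its slices in $\fW=\pmp(H)$.  Hence it lies in $\pmp(G\times H)$.
Thus the map $u\otimes v\mapsto u\times v$ has surjective adjoint, and so is injective.  It is a weakly complete quotient map
by \cite[Prop.\ 1.11]{oztops}.

{\bf (iii)} By \cite[Thm.\ 3.1]{oztops}, the corresponding map for $\sop$ is a weakly complete surjection, and is bijective whenever the
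map in (ii) is.
\end{proof}

\section{Discussion}

\subsection{On the resonant exponents}
For $G=\mathrm{SL}_n(\Ree)$ each rank one subgroup is $\mathrm{SL}_2(\Ree)$, and the zeros and poles of $c_\beta$ lie in $\frac{1}{2}\Zee$.
The discrete series in (F3) come from blocks of size two, so $\Lambda^0_\beta\in\frac{1}{4}\Zee$.  We may thus take $n_G=4$.
Each $4(\rho_I)_\beta$ is an integer between $1$ and $2n-2$, which gives the description stated in the introduction.

Non-resonance was used only in Lemma \ref{lem:jinverse}.  At a resonant exponent the operators $\fJ(\pi,\zeta)$ may have a kernel
for some $\zeta$ with $\re\zeta=s\rho_I$, and then our proof of Theorem \ref{theo:inversion} does not apply.
{\em Does Theorem \ref{theo:main} hold at the resonant exponents, in every rank?}

\subsection{Other connected groups}
In Theorem \ref{theo:truncation} the group acts trivially on the coefficients $\fB(E)$.  A semidirect product such as $G\ltimes\Ree^n$
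leads to coefficients on which $G$ acts non-trivially, and our argument says nothing about these.
{\em Is $\cvp=\pmp$ for every connected locally compact group?}

\end{document}
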